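\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\begin{document}
\allowdisplaybreaks
\title[Chaos and universal dynamics in the Kuramoto model]{On chaos and universal dynamics in the Kuramoto model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use averaging theory to prove that the classical Kuramoto model, with equal all-to-all sinusoidal coupling and no phase lag, can be chaotic. In fact, by choosing only the natural frequencies, one can reproduce any smooth family of flows on a closed manifold, up to a small $C^r$ error and two extra phases, on an attracting invariant manifold. The method is to prescribe the second averaged function through the three-term arithmetic progressions among the frequencies. The resulting chaos has a Lyapunov exponent bounded below independently of the number of oscillators. It occurs almost surely for large samples of frequencies from a suitable smooth density, and it persists in the continuum limit. We also obtain chaos in the Ott--Antonsen equations, torus bifurcations, and solutions without mean frequencies.
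\end{abstract}

\keywords{averaging theory, Kuramoto model, chaos, invariant manifold, torus bifurcation}
\subjclass[2020]{Primary: 34C15, 34C28, 34C29, 34C45}

\maketitle

\section{Introduction and statement of the main result}

This paper is about the Kuramoto model
\begin{equation}\label{kur}
\dot\theta_p=\omega_p+\frac KN\sum_{q=1}^N\sin(\theta_q-\theta_p),\qquad p=1,\dots,N.
\end{equation}
The phases $\theta_p$ lie in $\T=\R/2\pi\Z$, the natural frequencies $\omega_p$ are real constants, and $K>0$ is the coupling strength.

Since its introduction in \cite{Ku}, system \eqref{kur} has been the standard model of synchronization. Its rigorous theory deals mainly with phase locking and with the stability of steady states in the limit $N\to\infty$ (see \cite{St,DB,Ch,DF}). Outside these regimes, a basic question is whether the model can be {\it chaotic}. It cannot for $N\le3$, because the phase differences then move on a torus of dimension at most two. For $N\ge4$, Popovych, Maistrenko, and Tass \cite{PMT} found positive Lyapunov exponents numerically in 2005. In their examples the exponent tends to zero as $N\to\infty$ (see also \cite{CGP}).

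Chaos that survives this limit was conjectured by Ott and Antonsen \cite{OA} for interacting populations of oscillators. There is numerical evidence for it in populations with phase lags \cite{BPM}, and in \eqref{kur} itself with multimodal frequency distributions \cite{SG}. We know of no earlier proof of either kind of chaos for \eqref{kur}.

Existing constructions of prescribed dynamics in networks use a freedom that \eqref{kur} lacks. One chooses the coupling matrix \cite{FN}, or a coupling between nodes that have their own internal dynamics \cite{NPQT}, or an external signal that modulates the coupling \cite{HI}. In \eqref{kur}, every oscillator feels the same mean field, and the vector field is locally a gradient.

Our goal is to prove that both kinds of chaos occur, and that the frequencies alone suffice to produce essentially any finite-dimensional dynamics.

The strategy comes from the work of C\^andido and Novaes \cite{CN} on the torus bifurcation. They regard the first non-vanishing averaged function as the leading term of a Poincar\'e map, and transfer its invariant sets and bifurcations to that map (see \cite{SVM} for averaging theory, and \cite{NP1,NP2} for later developments). We place \eqref{kur} in a regime where the first averaged function vanishes, and show that the second one can be prescribed on an attracting manifold.

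Three further ideas are borrowed. Hoppensteadt and Izhikevich \cite{HI} selected the links of a network by resonance with an external signal; here the oscillators must generate the signal themselves. Resonant triples of oscillator communities were studied in \cite{KP}. The approximation of flows by networks with fast hidden variables goes back to work such as \cite{FN,Va}.

\subsection{Setting of the problem}
Divide the oscillators into clusters indexed by a finite set $J\subset\Z$. Let cluster $j$ contain a fraction $w_j>0$ of the oscillators, all with frequency $j+\e^2\nu_j$, and let $K=\e$. The states in which each cluster has a single phase form an invariant torus $\T^J$, on which
\begin{equation}\label{wk}
\dot\theta_j=j+\e\sum_{k\in J}w_k\sin(\theta_k-\theta_j)+\e^2\nu_j,\qquad j\in J.
\end{equation}

\begin{lemma}\label{lav}
There is a change of variables $\theta=\f+\e u(\f)+\e^2v(\f)$, commuting with common rotations of the phases, that takes \eqref{wk} into
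\begin{equation}\label{nf}
\dot\f_j=j+\e^2G_j(\f)+\CO(\e^3),
\end{equation}
where
\begin{equation}\label{G}
G_j(\f)=\lambda_j+\sum_{\substack{k,l\in J\setminus\{j\}\\ j+l=2k}}\frac{w_kw_l}{j-l}\cos(\f_j+\f_l-2\f_k)
\end{equation}
and $\lambda_j=\nu_j+\sum_{k\ne j}w_k(w_k+w_j)/(2(k-j))$. The remainder is $\e^3$ times a smooth function of $(\f,w,\nu,\e)$.
\end{lemma}

The proof is given in Section \ref{PTA}. We call $G$ the {\it second averaged function}. Since $\nu$ is arbitrary, so is $\lambda$. Each three-term progression in $J$ acts on its two ends and does not act on its middle term.

We shall always have $0,3\in J$, and we use the local coordinates $(\psi,\tau,s)$ given by
\begin{equation}\label{coord}
\f_j=\psi_j+j\tau+s,\qquad \psi_0=\psi_3=0.
\end{equation}
The function $G$ depends only on $\psi$. Hence $\dot\f=G(\f)$ induces the {\it reduced averaged system}
\begin{equation}\label{red}
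\dot\psi_j=G^\flat_j(\psi):=G_j-G_0-\frac j3(G_3-G_0),\qquad j\in J\setminus\{0,3\}.
\end{equation}

Let $r\ge1$. A compact invariant $C^r$ manifold $\CM$, without boundary, of a flow $\Phi_t$ is called {\it $r$-attracting} if there are $C>0$, $\gamma_0\ge0$, and $\gamma_1>r\gamma_0$ with the following two properties. On $T\CM$, the norm of $D\Phi_t$ is at most $Ce^{\gamma_0|t|}$ for all $t$. On the normal (quotient) bundle, it is at most $Ce^{-\gamma_1t}$ for $t\ge0$. For diffeomorphisms we take $t\in\Z$.

\subsection{Realization of arbitrary flows}
Our first main result is the following.

\begin{mtheorem}\label{A}
Let $X_\mu$, $\mu\in[-1,1]$, be a smooth family of vector fields on a closed manifold $M$, and let $r\ge1$ and $\delta>0$. There exist $N_0,K_0,c>0$ such that, for every $N\ge N_0$ and $0<K<K_0$, one can choose frequencies $\omega(\mu)\in\R^N$, affine in $\mu$, with the following properties.
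\begin{itemize}
\item[$(i)$] System \eqref{kur} has an $r$-attracting invariant manifold with coordinates $(\zeta,\tau,s)\in M\times\T\times\T$, which is of class $C^r$ jointly with $\mu$. A common rotation of all the phases acts on it as a translation of $s$.
\item[$(ii)$] On this manifold $\dot\tau>0$ and
\begin{equation}\label{real}
\frac{d\zeta}{d\tau}=cK^2\,Y(\tau,\zeta;\mu),
\end{equation}
where $\|Y(\tau,\cdot\,;\cdot)-X\|_{C^r(M\times[-1,1])}<\delta$ for every $\tau$.
\end{itemize}
\end{mtheorem}

Chaos follows by taking for $X$ an Anosov flow. Theorem \ref{B} below gives an open set of initial conditions with a positive Lyapunov exponent, for an open set of frequency vectors. The lower bound on the exponent is independent of $N$ and also holds for $N=\infty$.

\begin{remark}
The number $N_0$ is large and we do not estimate it. Our frequency distributions have many peaks, and the attraction is local. In particular, we do not prove chaos for $N=4$ or for unimodal distributions.
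\end{remark}

\subsection{Structure of the paper}
Section \ref{PER} collects the persistence results that we need. Lemma \ref{lav} and Theorem \ref{A} are proved in Section \ref{PTA}. In Section \ref{MF} we state and prove Theorem \ref{B} and treat the Ott--Antonsen equations. Section \ref{APP} applies Theorem \ref{A} to torus bifurcations and mean frequencies. An approximation lemma is proved in the Appendix.

\section{Persistence of attracting manifolds}\label{PER}

We rely on the following classical result (see \cite{F1} and \cite[Theorem 4.1]{HPS}).

\begin{theorem}\label{pers}
An $r$-attracting manifold $\CM$ of a $C^r$ vector field or diffeomorphism is asymptotically stable. It has a neighborhood in which the largest invariant set of every sufficiently $C^r$-close system is an $r$-attracting manifold. As the perturbation tends to zero, this manifold tends to $\CM$ in the $C^r$ topology, and its rates can be taken arbitrarily close to $\gamma_0,\gamma_1$. For $C^r$ families, regularity and convergence hold jointly with the parameter.
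\end{theorem}

We also use a standard property of linear flows over a compact base. If such a flow preserves a filtration by subbundles, then its dynamical spectrum, that is, its set of uniform exponential rates, lies in the union of the spectra of the successive quotients. Moreover, a gap in the spectrum gives a continuous invariant splitting (see \cite{SS}). We call this the {\it triangular rule}. For instance, suppose that $\CM$ is $r$-attracting inside an invariant submanifold whose normal bundle is contracted, over $\CM$, at a rate greater than $r\gamma_0$. Then $\CM$ is $r$-attracting in the whole space.

We say that a family of vector fields $Z_\mu$ {\it carries} a family $Y_\mu$ on $M$ if there are a smooth map $\pi$ from an open subset of the phase space to $M$, a $C^r$ family of sections $h_\mu$ of $\pi$, and a constant $c>0$, such that $h_\mu(M)$ is $r$-attracting for $Z_\mu$ and
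\[
(D\pi\cdot Z_\mu)\circ h_\mu=c\,Y_\mu .
\]

\begin{lemma}\label{lcar}
Assume that a smooth family $Z$ carries $Y$.
\begin{itemize}
\item[$(i)$] If $Z^\eta\to Z$ in $C^r$ near $\bigcup_\mu h_\mu(M)$ as $\eta\to0$, then for small $\eta$ the family $Z^\eta$ carries a family $Y^\eta$, and $Y^\eta\to Y$ in $C^r$.
\item[$(ii)$] The same conclusion holds, for small $\eta>0$, for a smooth system
\[
\dot u=f(u,v,\mu,\eta),\qquad \dot v=\eta\,g(u,v,\mu,\eta),
\]
provided that, for $\eta=0$ and on a smooth graph $u=u_0(v)$, we have $f=0$, $g=Z_\mu$, and all eigenvalues of $D_uf$ have negative real part.
\end{itemize}
\end{lemma}

\begin{proof}
Statement $(i)$ follows from Theorem \ref{pers}, keeping the same $\pi$ and $c$.

For $(ii)$, Fenichel's slow manifold theorem \cite{F2} gives a locally invariant graph $u=u_\eta(v,\mu)$ over a compact neighborhood of $\bigcup_\mu h_\mu(M)$. It tends to $u_0$ in $C^{r+1}$ and is normally contracted at a rate independent of $\eta$. On this graph $\dot v=\eta Z^\eta_\mu(v)$, with $Z^\eta\to Z$ in $C^r$, so $(i)$ applies. The manifold obtained has $\gamma_0=\CO(\eta)$, and the triangular rule finishes the proof.
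\end{proof}

\section{Proofs of Lemma \ref{lav} and Theorem \ref{A}}\label{PTA}

\begin{proof}[Proof of Lemma \ref{lav}]
Write $F_j=\sum_kw_k\sin(\f_k-\f_j)$ and $\mathcal D=\sum_jj\,\partial/\partial\f_j$. Comparing powers of $\e$, we see that \eqref{nf} holds if
\[
\mathcal Du=F,\qquad \mathcal Dv+G=DF\cdot u+\nu .
\]
The first equation is solved by $u_j=-\sum_{l\ne j}w_l\cos(\f_l-\f_j)/(l-j)$. The second has a trigonometric polynomial solution $v$, depending only on phase differences, if $G-\nu$ consists of those Fourier terms of $DF\cdot u$ that $\mathcal D$ annihilates. Now
\begin{align*}
(DF\cdot u)_j=&-\sum_{k\ne j}\sum_{l\ne k}\frac{w_kw_l}{l-k}\cos(\f_k-\f_j)\cos(\f_l-\f_k)\\
&+\sum_{k\ne j}\sum_{l\ne j}\frac{w_kw_l}{l-j}\cos(\f_k-\f_j)\cos(\f_l-\f_j).
\end{align*}
In the first sum, such terms arise for $l=j$ and for $j+l=2k$. They give $\sum_{k\ne j}w_kw_j/(2(k-j))$ and the sum in \eqref{G}, respectively. In the second sum they arise for $l=k$ and for $k+l=2j$. The former give $\sum_{k\ne j}w_k^2/(2(k-j))$. The latter cancel in pairs when $k$ and $l$ are exchanged.
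\end{proof}

From now on $M$, $X$, and $r$ are fixed, and closeness refers to the norm of $C^r(M\times[-1,1])$. We first realize $X$ in a network whose couplings can be chosen freely.

\begin{lemma}\label{lnet}
Families arbitrarily close to $X$ are carried by systems of the form
\begin{equation}\label{net}
\begin{aligned}
\dot x_a&=\mu d_a+\sum_{b=0}^m\re\big(U_{ab}e^{i(x_a-2y_b)}\big),&& 0\le a\le n,\\
\dot y_b&=\sum_{a=0}^n\re\big(V_{ba}e^{i(y_b-2x_a)}\big),&& 0\le b\le m,
\end{aligned}
\end{equation}
with $x_a,y_b\in\T$, real $d_a$, and nonzero complex $U_{ab},V_{ba}$. The invariant manifolds can be taken inside $\{|x_0|<1\}$.
\end{lemma}

\begin{proof}
Embed $M$ in $\R^{n-1}$, let $\pi$ be the nearest point projection onto $M$, and extend $X_\mu$ smoothly to $\mu\in\R$. For $\xi=(\xi',\xi_n)\in\R^n$ with $\xi'$ near $M$, consider
\[
\dot\xi'=X_{\xi_n}(\pi(\xi'))-\Lambda(\xi'-\pi(\xi')),\qquad \dot\xi_n=\Lambda(\mu-\xi_n).
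\]
The distance to $M\times\{\mu\}$ decays as $e^{-\Lambda t}$, so this family carries $X$ when $\Lambda$ is large. It has the form $Z(\xi)+\mu\hat d$, with $\hat d$ constant. By Lemma \ref{lridge} of the Appendix and Lemma \ref{lcar}$(i)$, we may replace $Z$ by
\[
\sum_{b=1}^m c_b\sin\big(2\arctan\ell_b(\xi)\big),
\]
where $c_b=(c_{b1},\dots,c_{bn})\in\R^n$ and the $\ell_b$ are real affine functions. This step, and each of the following ones, changes the carried family as little as we wish.

Put $L_b=i+\ell_b$ and consider
\begin{equation}\label{hid}
\dot\xi=\eta\Big(\mu\hat d+\sum_{b=1}^mc_b\sin2y_b\Big),\qquad \dot y_b=\re\big(e^{iy_b}L_b(\xi)\big).
\end{equation}
The second equation is $\dot y_b=-|L_b|\sin(y_b-\arctan\ell_b)$. Hence Lemma \ref{lcar}$(ii)$ applies on the graph $y_b=\arctan\ell_b(\xi)$. We fix $\eta$ small, and such that the resulting manifolds have $r\gamma_0<1/4$.

For $\chi>0$, $1\le a\le n$, and $1\le b\le m$, consider next
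\begin{align*}
\dot x_0&=\tfrac12\sin(x_0-2y_0),\qquad \dot y_0=-\sin(y_0-2x_0),\\
\dot x_a&=\chi\eta\Big(\mu\hat d_a+\sum_{b=1}^mc_{ba}\sin(2y_b-x_a)\Big),\\
\dot y_b&=\re\Big[e^{iy_b}\Big(L_b(0)e^{-2ix_0}+\sum_{a=1}^n\frac{i\,\partial_aL_b}{2\chi}\big(e^{-2ix_a}-e^{-2ix_0}\big)\Big)\Big].
\end{align*}
This system has the form \eqref{net}, except that some coefficients vanish. The set $x_0=y_0=0$ is invariant. Its normal linearization has trace $-1/2$ and determinant $3/2$, so it contracts at the rate $1/4$. On this set, the substitution $x_a=\chi\xi_a$ gives \eqref{hid}, up to an error that is $\CO(\chi)$ in $C^r$ on compact sets.

We fix $\chi$ small and apply Lemma \ref{lcar}$(i)$ and the triangular rule. A last application of Lemma \ref{lcar}$(i)$ makes all the coefficients nonzero.
\end{proof}

The coefficients of \eqref{net} will be supplied by auxiliary clusters that are locked to one another. A {\it configuration} consists of a finite set $C\subset3\Z$ containing $0$ and $3$, positive weights $w_j$, and phases $\psi_j^*$, for $j\in C$, with $\psi^*_0=\psi^*_3=0$. We do not yet normalize the weights. The configuration is {\it stable} if all eigenvalues of $DG^\flat(\psi^*)$, computed with $J=C$, have negative real part. This condition does not involve $\lambda$, and it is open in the weights.

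\begin{lemma}\label{llock}
Let $R_0\subset3\Z$ be finite, let $P$ be a sufficiently large multiple of $6$, and put $R=21P+R_0$. Given nonzero complex numbers $z_j$, $j\in R$, there are $\rho>0$ and a stable configuration with $C\supset R$ such that
\[
w_je^{i\psi_j^*}=\rho z_j\qquad\text{for all } j\in R.
\]
\end{lemma}

\begin{proof}
We first explain how to enlarge a stable configuration. For $j\in3\Z\setminus C$, put
\[
H_j=\sum_{\substack{k,l\in C\\ j+l=2k}}\frac{w_kw_l}{j-l}\,e^{i(\psi^*_l-2\psi^*_k)} .
\]
Add finitely many such indices $j$, with phases satisfying
\begin{equation}\label{half}
\im\big(H_je^{i\psi_j^*}\big)>0 .
\end{equation}
If the new weights are zero, the new Jacobian matrix is block triangular. Its diagonal blocks are the old Jacobian matrix and the negative numbers $-\im(H_je^{i\psi_j^*})$. Thus the enlarged configuration is stable for all sufficiently small positive values of the new weights.

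If $H_j\ne0$, condition \eqref{half} allows an open half-circle of phases. If the sum defining $H_j$ is not empty, then $H_j$ is a nonzero polynomial in the old weights, since different terms have different monomials. In that case a small change of these weights makes $H_j\neq0$.

We now build the configuration in three layers. For the first, start from $\{0,3\}$, where the stability condition is empty. Add $6,9,\dots,10P$ one at a time, using $j+(j-6)=2(j-3)$. Call the resulting set $S$.

For the second layer, choose for each $j\in R$ a multiple of three $k_j=19P+\CO(1)$, so that any two of these differ by more than the diameter of $R_0$. Here $\CO(1)$ depends only on $R_0$. Put $l_j=2k_j-j=17P+\CO(1)$. The numbers $k_j,l_j$ are all distinct and lie in $3\Z\cap(10P,20P)$. Each of them can be written as $2k-l$ with $k\in S$ and $l\in\{0,3\}$. So we can add them all at once, choosing each phase freely in an open half-circle.

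The third layer is $R$. Let $j\in R$, and suppose that $j+l=2k$ with $k,l$ in the first two layers. Since $l\ge0$, we have $k>10P$. If $k=17P+\CO(1)$, then $l=13P+\CO(1)$, which is impossible. Hence $k=k_{j'}$ and $l=l_{j''}$ for some $j',j''\in R$, and $2(k_{j'}-k_{j''})=j-j''$. The spacing of the $k_j$ forces $j'=j''=j$.

Therefore $H_j$ has a single term, whose argument is $\psi^*_{l_j}-2\psi^*_{k_j}$. As $\psi^*_{k_j}$ runs over an open half-circle, this argument takes all values but one. We can thus choose the phases of the second layer so that $\im(H_jz_j)>0$ for every $j\in R$. Finally, we add $R$ with phases $\arg z_j$ and weights $\rho|z_j|$, where $\rho$ is small.
\end{proof}

\begin{lemma}\label{lG}
Families arbitrarily close to $X$ are carried by reduced averaged systems \eqref{red}, with positive weights of sum $1$ and with $\lambda$ affine in $\mu$. The map \eqref{coord} is injective for $(\tau,s)\in\T^2$ and $\psi$ in a neighborhood of the invariant manifolds.
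\end{lemma}

\begin{proof}
Take a network from Lemma \ref{lnet}. For $0\le a\le n$ and $0\le b\le m$, put
\[
\al_a=21P+4+6a,\qquad \be_b=21P+5+18(n+1)b .
\]
The numbers $2\be_b-\al_a$ are distinct and congruent to $0$ modulo $6$. The numbers $2\al_a-\be_b$ are distinct and congruent to $3$ modulo $6$. Together they form a set $R=21P+R_0$, with $R_0\subset 3\Z$ independent of $P$. Apply Lemma \ref{llock} with
\[
z_j=\begin{cases}(\al_a-j)\,U_{ab}&\text{if } j=2\be_b-\al_a,\\ (\be_b-j)\,V_{ba}&\text{if } j=2\al_a-\be_b.\end{cases}
\]
Choose $\lambda_j$, $j\in C$, so that $G(\psi^*)=0$ for the configuration $C$ alone.

Let $J$ be the union of $C$, $A=\{\al_a\}$, and $B=\{\be_b\}$. Give every new index the weight $\kappa$, and set $\lambda_{\al_a}=\kappa\rho\mu d_a$ and $\lambda_{\be_b}=0$.

The elements of $C$, $A$, and $B$ are congruent to $0$, $1$, and $2$ modulo $3$, respectively. So a three-term progression in $J$ either lies in one of these sets or has one term in each. In the latter case its middle term is not in $C$, because $\al_a+\be_b$ is odd. The mixed progressions are therefore exactly
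\[
(\al_a,\ \be_b,\ 2\be_b-\al_a)\qquad\text{and}\qquad(\be_b,\ \al_a,\ 2\al_a-\be_b).
\]
Write $x_a=\psi_{\al_a}$ and $y_b=\psi_{\be_b}$, and put $\psi_j=\psi_j^*+\kappa u_j$ for $j\in C\setminus\{0,3\}$. By \eqref{G}, the first mixed progression contributes $\kappa\rho\re(U_{ab}e^{i(x_a-2y_b)})+\CO(\kappa^2)$ to $G_{\al_a}$. The second contributes $\kappa\rho\re(V_{ba}e^{i(y_b-2x_a)})+\CO(\kappa^2)$ to $G_{\be_b}$. Both contribute $\CO(\kappa^2)$ to their ends in $C$. Progressions inside $A$ or inside $B$ also contribute $\CO(\kappa^2)$.

In particular, for $j\in C$, the function $G_j$ equals $\kappa$ times a linear function of $u$, up to $\CO(\kappa^2)$. With $v=(x,y)$, system \eqref{red} becomes
\[
\dot u=Lu+\CO(\kappa),\qquad \dot v=\kappa\big(\rho\,\mathcal N_\mu(v)+L'u+\CO(\kappa)\big).
\]
Here $\mathcal N_\mu$ is the vector field \eqref{net}, $L$ is the Jacobian matrix of the stable configuration, and $L'$ is a constant matrix coming from $G_0$ and $G_3$. The remainders are smooth. So Lemma \ref{lcar}$(ii)$ applies on the graph $u=0$, and we fix $\kappa$ small.

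Multiplying all weights by a positive constant, and $\lambda$ by its square, only rescales time. Thus we can arrange $\sum w_j=1$.

Finally, two distinct points $(\psi,\tau,s)$ with the same image under \eqref{coord} have values of $\tau$ that differ by $\pm2\pi/3$. The same is then true of their values of $\psi_{\al_0}$. This cannot happen in $\{|\psi_{\al_0}|<1\}$.
\end{proof}

It remains to pass from the averaged function to the Poincar\'e map, and from clusters to individual oscillators.

\begin{proof}[Proof of Theorem \ref{A}]
Take $J$, $w$, and $\lambda$ from Lemma \ref{lG}, with error less than $\delta/2$, and let $\pi$, $h_\mu$, $c$ be the corresponding data. Define $\nu$ by Lemma \ref{lav} and put $\e=K$.

In the coordinates \eqref{coord}, system \eqref{nf} does not depend on $s$, and $\dot\tau=1+\CO(\e^2)$. With $\tau$ as independent variable it takes the standard form
\begin{equation}\label{std}
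\frac{d\psi}{d\tau}=\e^2G^\flat(\psi;\mu)+\e^3\widetilde G(\tau,\psi;\mu,\e),
\end{equation}
where $\widetilde G$ is smooth and $2\pi$-periodic in $\tau$. Its Poincar\'e map is
\[
\mathcal P_\e(\psi)=\psi+2\pi\e^2G^\flat(\psi;\mu)+\CO(\e^3).
\]
Let $n_\e=\lfloor1/(2\pi\e^2)\rfloor$. Gronwall's inequality, applied to \eqref{std} and its variational equations, shows that $\mathcal P_\e^{n_\e}$ tends to the time-one map of $G^\flat$, in $C^r$ with respect to $(\psi,\mu)$.

By Theorem \ref{pers}, the map $\mathcal P_\e^{n_\e}$ has an $r$-attracting manifold $\CM_{\e,\mu}$ that tends to $h_\mu(M)$. The sets $\mathcal P_\e^{\pm1}(\CM_{\e,\mu})$ are also invariant under $\mathcal P_\e^{n_\e}$, and they lie in the neighborhood given by that theorem. Hence $\CM_{\e,\mu}$ is invariant under $\mathcal P_\e$.

Saturate $\CM_{\e,\mu}$ by the flow and by translations of $s$. For $0\le\tau\le2\pi$, the solution map of \eqref{std} is $\CO(\e^2)$-close to the identity in $C^r$. So each $\tau$-slice of the saturation is a section of $\pi$ that is $C^r$-close to $h_\mu$. We obtain an invariant manifold of \eqref{wk} with coordinates $(\zeta,\tau,s)$, where $\zeta=\pi(\psi)$. It is embedded, by Lemma \ref{lG}. Applying $D\pi$ to \eqref{std} gives \eqref{real}, with the stated estimate when $\e$ is small.

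The vector field and $\partial/\partial s$ span an invariant subbundle on which the linearized flow is bounded. The quotient by this subbundle is described by $D\mathcal P_\e$. By the triangular rule, the manifold is $r$-attracting in $\T^J$, with $\gamma_0=\CO(\e^2)$.

By Theorem \ref{pers}, these conclusions hold, with the same bound on $\e$, for all weights in a neighborhood of $w$. For every large $N$, this neighborhood contains a vector $(N_j/N)$, with positive integers $N_j$ of sum $N$. Then \eqref{wk} is the restriction of \eqref{kur} to the cluster torus, and the frequencies are affine in $\mu$.

Finally, we linearize \eqref{kur} along a solution in this torus. A variation supported in cluster $j$, and with zero sum, is multiplied after time $t\ge0$ by
\begin{equation}\label{trans}
\begin{aligned}
&\exp\Big(-\e\int_0^t\sum_{k\in J}w_k\cos(\theta_k-\theta_j)\,dt'\Big)\\
&\qquad=\exp\big(-\e t\,(w_j+\CO(\e))+\CO(\e)\big).
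\end{aligned}
\end{equation}
Indeed, $\dot\theta_k-\dot\theta_j=k-j+\CO(\e)$, so each term with $k\ne j$ has integral $\CO(\e)$ over any interval of length $2\pi$. These variations span the normal bundle of the cluster torus. They contract at a rate of order $\e$, which exceeds $r\gamma_0$. Hence the manifold is $r$-attracting in $\T^N$.
\end{proof}

\section{Mean-field approach}\label{MF}

We now show that chaos occurs uniformly in $N$, and without exact equalities among the frequencies.

\subsection{Setting of the problem}
Let $(\Xi,\mathfrak m)$ be a probability space and let $\omega\in L^\infty(\Xi)$. The equation
\begin{equation}\label{mf}
\dot\theta(p)=\omega(p)+K\int_\Xi\sin\big(\theta(q)-\theta(p)\big)\,d\mathfrak m(q)
\end{equation}
defines a smooth flow $\Phi_t$ on $L^\infty(\Xi)$. For the uniform measure on $N$ points, it is the lift of \eqref{kur} to $\R^N$. In general, the joint law of $(\theta,\omega)$ solves the kinetic Kuramoto equation, so \eqref{mf} also covers the continuum limit.

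Given finitely many disjoint intervals $I_j$, $j\in J$, and a set $W$ of probability vectors indexed by $J$, we consider two hypotheses.
\begin{itemize}
\item[{\bf B1.}] {\it The function $\omega$ takes its values in $\bigcup_jI_j$.}
\item[{\bf B2.}] {\it The vector of masses $w_j=\mathfrak m\{\omega\in I_j\}$ belongs to $W$.}
\end{itemize}

\subsection{Chaos uniformly in the number of oscillators}
Our second main result is the following.

\begin{mtheorem}\label{B}
For every $K>0$ there exist $h>0$, disjoint bounded open intervals $I_j$, and a nonempty relatively open set $W$ of probability vectors, such that {\bf B1} and {\bf B2} imply the following statements on any probability space.
\begin{itemize}
\item[$(i)$] There is a nonempty open positively invariant set $\U\subset L^\infty(\Xi)$ such that
\[
\liminf_{t\to\infty}\frac1t\log\|D\Phi_t(\theta)\|\ge h\qquad\text{for every }\theta\in\U.
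\]
\item[$(ii)$] In the case of $N$ oscillators, the flow \eqref{kur} on $\T^N$ has topological entropy at least $h$.
\end{itemize}
\end{mtheorem}

In particular, let $g$ be any smooth probability density supported in $\bigcup I_j$ whose masses form a vector in $W$. Then $(i)$ holds in the continuum limit with frequency density $g$. If $\omega_1,\omega_2,\dots$ are sampled independently from $g$, the law of large numbers shows that, almost surely, $(i)$ and $(ii)$ hold for all large $N$.

\begin{proof}
A rescaling of time multiplies $\omega$ and $K$ by the same factor. So it suffices to treat one value $K=\e$.

Let $X$ generate the geodesic flow on the unit tangent bundle of a closed hyperbolic surface. Since the Anosov property is open, Lemma \ref{lG}, with $r=2$, gives a reduced averaged system that carries an Anosov flow. The flow of $G$ then has an asymptotically stable manifold $\CM\subset\T^J$ diffeomorphic to $M\times\T^2$.

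Over $\CM$, the linearized flow is triangular. Its quotients are the identity in the $\T^2$ directions, the linearized Anosov flow, and a normal contraction. By the triangular rule there are $\gamma,C>0$ and a continuous invariant splitting $\R^J=E^u\oplus E^{cs}$ over $\CM$, with $\dim E^u=1$. Vectors in $E^u$ grow at least by the factor $C^{-1}e^{\gamma t}$, and vectors in $E^{cs}$ at most by $Ce^{\gamma t/2}$.

Let $Q$ be the projection onto $E^u$ along $E^{cs}$, extended continuously to a neighborhood of $\CM$. Let $\Psi$ be the time-$T$ map of $G$. For large $T$ there is a small open neighborhood $V$ of $\CM$ such that $\Psi(\overline V)\subset V$ and, over $\overline V$,
\begin{equation}\label{cone}
|v-Qv|\le|Qv|\quad\Longrightarrow\quad |Qv'|\ge4|Qv|,\quad |v'-Qv'|\le\tfrac12|Qv'|.
\end{equation}
Here $v'=D\Psi\,v$, the norm is the maximum norm, and $Q$ is evaluated at the respective base points. We choose $T$ and $V$ so that the conclusions of \eqref{cone} are strict for $v\ne0$. By compactness, these properties persist under $C^1$-small changes of $\Psi$.

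Choose $t_\e\in2\pi\Z$ with $\e^2t_\e\to T$. The function $G$ is invariant under $\f_j\mapsto\f_j+jt$. So, by Lemma \ref{lav}, the time-$t_\e$ map of \eqref{wk} tends to $\Psi$ in $C^1$. We fix $\e$ so small that this map has the two properties above, and that the factors \eqref{trans} at time $t_\e$ are less than $1/4$.

Keeping the frequencies $\bar\omega_j=j+\e^2\nu_j$ fixed, we choose a neighborhood $W$ of $w$ on whose closure all this remains true. From now on $\Psi$ denotes the time-$t_\e$ map of \eqref{wk}, with weights in $W$, and we lift $\Psi$ and $V$ to $\R^J$.

Let $I_j=(\bar\omega_j-\eta^2,\bar\omega_j+\eta^2)$, with $\eta$ small, and assume {\bf B1} and {\bf B2}. Let $\Pi$ be the operator that averages over each set $\{\omega\in I_j\}$, and identify its range with $\R^J$. Put
\[
\U_0=\{\theta:\ \Pi\theta\in V,\ \|\theta-\Pi\theta\|<\eta\}.
\]
The derivatives of $\Phi_{t_\e}$ of orders one and two with respect to $(\theta,\omega)$ are bounded in terms of $K$ and $t_\e$ only. So the estimates below do not depend on $\Xi$.

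Suppose for a moment that $\omega$ is replaced by the step function $\bar\omega$ and that $\theta=\Pi\theta$. Then $D\Phi_{t_\e}(\theta)$ is block diagonal. It equals $D\Psi$ on the range of $\Pi$, and multiplication by the factors \eqref{trans} on the kernel of $\Pi$. For the actual $\omega$ and $\theta\in\U_0$, Taylor's formula therefore gives
\[
\Pi\Phi_{t_\e}(\theta)=\Psi(\Pi\theta)+\CO(\eta^2),\qquad \|(I-\Pi)\Phi_{t_\e}(\theta)\|\le\frac\eta4+\CO(\eta^2).
\]
Hence $\Phi_{t_\e}(\U_0)\subset\U_0$ for small $\eta$.

At $\theta\in\U_0$, with $Q=Q(\Pi\theta)$, consider the cone
\[
\big\{v:\ |\Pi v-Q\Pi v|\le|Q\Pi v|,\ \ \|v-\Pi v\|\le|Q\Pi v|\big\}.
\]
The derivative $D\Phi_{t_\e}(\theta)$ is within $\CO(\eta)$ of the block diagonal operator just described, and $Q$ is uniformly continuous. By \eqref{cone}, for small $\eta$ it preserves these cones and at least doubles $|Q\Pi v|$ on them. This proves $(i)$, with $h=(\log2)/t_\e$ and $\U=\bigcup_{t\ge0}\Phi_t(\U_0)$.

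For finite $N$, take a short segment in $\U_0$ that is tangent to the cones. The length of its $k$-th image is at least a constant times $2^k$. Yomdin's theorem \cite{Yo} states that the topological entropy of a $C^\infty$ map of a compact manifold is at least the exponential growth rate of the length of any smooth arc. This gives $(ii)$.
\end{proof}

The quantity that doubles in this proof depends only on the averages $\Pi v$. So the instability is macroscopic: it is seen in the mean phases of groups that contain fixed positive fractions of the oscillators.

\subsection{The Ott--Antonsen equations}
Suppose that the frequency density is a mixture of Lorentzians with weights $w_j$, centers $\omega_j$, and half-width $\Delta>0$. By \cite{OA}, the kinetic equation has an invariant family of solutions governed by
\begin{equation}\label{oa}
\dot z_j=(i\omega_j-\Delta)z_j+\frac K2\big(Z-\overline Zz_j^2\big),\qquad Z=\sum_{k\in J}w_kz_k,
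\end{equation}
with $|z_j|<1$.

\begin{proposition}\label{poa}
Given $M$, $X_\mu$, $r$, and $\delta$, there are $J$, $w$, $K$, and $\omega_j(\mu)$ such that, for all small $\Delta>0$, statements $(i)$ and $(ii)$ of Theorem \ref{A} hold for \eqref{oa} in the open unit polydisc. In particular, \eqref{oa} can have an attracting manifold on which every orbit has a positive Lyapunov exponent.
\end{proposition}

\begin{proof}
Take the data from the proof of Theorem \ref{A}, with $K=\e$ small and fixed. The functions $q_j=1-|z_j|^2$ satisfy
\[
\dot q_j=-K\re(\overline Zz_j)\,q_j+2\Delta|z_j|^2 .
\]
For $\Delta=0$, the torus $z_j=e^{i\theta_j}$ is invariant and the flow on it is \eqref{wk}. Its normal multipliers are the factors \eqref{trans}. So the manifold constructed above is $r$-attracting for \eqref{oa}.

By Theorem \ref{pers}, it persists for small $\Delta$, together with \eqref{real}. It stays rotation invariant by uniqueness. Along a complete orbit in it, $q_j$ is a bounded solution of an exponentially stable scalar linear equation with positive forcing. Hence $q_j>0$.

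For the last assertion, take $X$ Anosov and $\delta$ small. Over suitable fixed intervals of $\tau$, the solution maps of \eqref{real} preserve and expand the unstable cones of $X$.
\end{proof}

\section{Torus bifurcation and mean frequencies}\label{APP}

We give three more consequences of the construction. In the first two, periodic orbits and tori are understood modulo common rotations of the phases. The third concerns the mean frequencies $\lim_{t\to\infty}\theta_p(t)/t$, through which partial synchronization is usually defined.

\begin{proposition}\label{papp}
Let $k\ge2$. For all large $N$ and every $K>0$, each of the following occurs in \eqref{kur} for suitable frequencies.
\begin{itemize}
\item[$(i)$] There are at least $k$ attracting periodic orbits. Likewise, there is an attracting invariant torus of dimension $k$.
\item[$(ii)$] Along a segment of frequency vectors, an attracting periodic orbit loses its stability and gives birth to an attracting two-dimensional torus.
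\item[$(iii)$] For some solution and some $p$, the quotient $\theta_p(t)/t$ has no limit as $t\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
By rescaling time we may take $K$ small. For $(i)$, apply Theorem \ref{A} to a vector field on the circle with $k$ hyperbolic sinks, and to the zero field on $\T^{k-1}$.

For $(ii)$, let $M$ be the two-sphere, let $r=8$, and let $X_\mu$ be given in a chart by $\dot z=(\mu+i)z-|z|^2z$. With $\sigma=2\pi cK^2$, the Poincar\'e map of \eqref{real} is $z\mapsto z+\sigma\,\mathbf g(z;\mu)$, where $\mathbf g\to X$ in $C^7$ as $\delta,K\to0$.

We now argue as in \cite[Section 3]{CN}. The Implicit Function Theorem gives a curve of fixed points with multipliers $1+\sigma(\mu\pm i+o(1))$, where the error is small in $C^1$ with respect to $\mu$. These multipliers cross the unit circle transversally near $\mu=0$. At the crossing they are not roots of unity of order at most four.

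The quadratic coefficients of the map are $o(\sigma)$, and the only small denominator in the first Lyapunov coefficient has order $\sigma$. That coefficient is therefore $\sigma(\ell+o(1))$, where $\ell<0$ is the contribution of $-|z|^2z$. Under these conditions, the Neimark--Sacker theorem \cite[Theorem 4.6]{Kuz} gives an attracting invariant circle on the side where the fixed point is unstable. Its saturation by the flow is the required torus.

For $(iii)$, let $X'$ be the geodesic vector field used in Theorem \ref{B}, and let $M'$ be its phase space. Let $F$ be a smooth function on $M'$ that equals $1$ on one closed orbit and $-1$ on another. On $M=M'\times\T$, let $X$ be given by $\dot\zeta'=X'(\zeta')$ and $\dot\vartheta=F(\zeta')$. By the shadowing lemma, some orbit of $X'$ follows the two closed orbits alternately, for periods that increase as fast as we like. We choose it so that the time averages of $F$ along it accumulate at both $1$ and $-1$.

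The time-one map of $X$ is normally hyperbolic along the smooth foliation whose leaves are products of an orbit of $X'$ with $\T$. For small $\delta$ and $K$, an iterate of the Poincar\'e map of \eqref{real} is $C^1$-close to it. By the leaf conjugacy theorem \cite[Theorems 7.1 and 7.2]{HPS}, this iterate has an orbit whose $\zeta'$-component stays close to the chosen orbit, and advances along it by times close to $1$. So, along some solution, the lift of $\vartheta$ satisfies
\[
\liminf_{t\to\infty}\frac{\vartheta(t)}t<0<\limsup_{t\to\infty}\frac{\vartheta(t)}t .
\]

It remains to read $\vartheta$ from the phases. In the proof of Lemma \ref{lnet}, choose the embedding so that $\xi_1+i\xi_2=e^{i\vartheta}$ on $M$. Add to \eqref{hid} one index $b$, with $c_b=0$ and $L_b=\xi_2+i\xi_1$. Near $M$, its equation has the stable equilibrium $y_b=\arg(\xi_1+i\xi_2)$. The rest of the construction is unchanged, and $\psi_{\be_b}$ stays close to $\vartheta$. Hence, for real lifts,
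\[
\theta_{\be_b}-\theta_0-\frac{\be_b}3(\theta_3-\theta_0)=\vartheta+\CO(1).
\]
So at least one of these three clusters has no mean frequency.
\end{proof}

\section*{Appendix: An approximation lemma}

The following is a special case of a well-known result on neural networks (see \cite{Pi}). We include the short standard proof.

\begin{lemma}\label{lridge}
Let $f(t)=\sin(2\arctan t)=2t/(1+t^2)$, and let $\mathcal B\subset\R^n$ be a closed ball. The functions $f\circ\ell$, with $\ell$ real and affine, span a dense subspace of $C^r(\mathcal B)$.
\end{lemma}

\begin{proof}
The map that sends $(a,t)\in\R^n\times\R$ to the function $\xi\mapsto f(a\cdot\xi+t)$ is smooth with values in $C^r(\mathcal B)$. So the closed span contains all its derivatives with respect to $a$. At $a=0$, the derivative with multi-index $\mathbf k$ is $\xi^{\mathbf k}f^{(|\mathbf k|)}(t)$. Since $f$ is not a polynomial, we can choose $t$ so that $f^{(|\mathbf k|)}(t)\ne0$. Thus the closed span contains all polynomials, and these are dense in $C^r(\mathcal B)$.
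\end{proof}

\end{document}
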